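\documentclass[reqno,a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\cD}{\mathcal D}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cM}{\mathcal M}
\newcommand{\wM}{\widetilde M}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\fp}{\mathrm{f.p.}\!}
\newcommand{\hot}{\mathbin{\widehat\otimes}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dep}{dep}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dom}{dom}

\begin{document}

\title[Resolvent traces without a Witt condition]
{Resolvent Trace Asymptotics on Stratified Spaces without a Witt Condition}
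\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a compact smoothly stratified space with an iterated cone-edge metric or, more generally, a smooth wedge metric. We prove complete expansions of the resolvent trace and the heat trace of the Hodge Laplacian, for the minimal and maximal de Rham complexes and for a class of intermediate ideal boundary conditions. No Witt condition, spectral gap or constancy of indicial roots is assumed. The power of the logarithm at each order is bounded in terms of the stratification. On every pseudomanifold a generic wedge metric attains this bound at all orders after the first three. In particular we determine the generic order of the pole of the zeta function at zero.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and statement of the main results}

Spectral geometry on spaces with iterated conical singularities goes back to Cheeger \cite{Ch1,Ch2}, who treated exact cones and piecewise flat spaces. A basic problem of the subject is to expand the resolvent trace and the heat trace of the Hodge Laplacian. For isolated cones and simple edges such expansions are due to Br\"uning and Seeley \cite{BS2,BS3} and to Mazzeo and Vertman \cite{MV}.

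Two results are available for curved spaces of arbitrary depth. Hartmann, Lesch and Vertman \cite{HLV} expand the resolvent trace under a spectral Witt condition, which keeps the spectra of the tangential operators out of $[-2,2]$. Albin and Gell-Redman \cite{AG} expand the heat trace for Dirac type operators of totally geodesic wedge metrics, provided the boundary families are invertible. For the Gauss-Bonnet operator, either hypothesis forces the space to be Witt. Without such a hypothesis one knows discreteness of the spectrum \cite{AC,ALMP2}, and a weak Weyl estimate for the minimal and maximal complexes \cite{AC}.

We remove the Witt condition and determine which logarithms occur. Let $M$ be a compact smoothly stratified space of dimension $n$. Write $\dep Y$ for the depth of a stratum $Y$, the regular stratum having depth zero. For integers $j\ge -n$ put
\begin{equation}\label{kappa}
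\kappa_j=\max\{\dep Y:\ \dim Y\ge -j\}-
\begin{cases}0,& n+j\text{ even},\\ 1,& n+j\text{ odd}.\end{cases}
\end{equation}
Wedge metrics are defined in \S\ref{spaces}; they include the iterated cone-edge metrics of \cite{HLV}. Admissible ideal boundary conditions are defined in \S\ref{ibc}; the minimal and maximal extensions of $d$ are always admissible.

\begin{theorem}\label{main}
Let $g$ be a wedge metric and $\cD$ an admissible ideal boundary condition on $M$. Let $\Delta$ be the associated Hodge Laplacian, on forms of one fixed degree or on all forms. For $2m>n$ the operator $(\Delta+z^2)^{-m}$ is trace class, and as $z\to\infty$ and $h\to0$,
\begin{align*}
\tr(\Delta+z^2)^{-m}&\sim z^{-2m}\sum_{j=-n}^\infty\sum_{\ell=0}^{\kappa_j}c_{j\ell}\,z^{-j}\log^\ell z,\\
\tr e^{-h^2\Delta}&\sim\sum_{j=-n}^\infty\sum_{\ell=0}^{\kappa_j}a_{j\ell}\,h^{j}\log^\ell h .
\end{align*}
The coefficients depend smoothly on $g$ in smooth families.
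\end{theorem}

Under the spectral Witt condition $\Delta$ is essentially self-adjoint, so this contains the expansion in the main theorem of \cite{HLV}. It also lowers the power of the logarithm allowed there by one whenever $n+j$ is odd. In depth one this parity is known from \cite{MV}. No further lowering is possible from order $3-n$ on, whatever the pseudomanifold.

\begin{theorem}\label{sharp}
In Theorem \ref{main} let $M$ be a pseudomanifold with $n\ge2$. Let $j\ge3-n$ and $\kappa_j\ge0$. The wedge metrics with $a_{j\kappa_j}\neq0$, equivalently $c_{j\kappa_j}\ne0$, form an open and dense set in the $C^\infty$ topology. If $j\ge4-n$, or if $M$ has no stratum of codimension two, then this set also meets the iterated cone-edge metrics in a dense subset of them.
\end{theorem}

By Baire's theorem a generic wedge metric attains all these bounds simultaneously. It is left open in \cite{HLV} whether terms $z^{-2m}\log z$ can be excluded in higher depth. The case $j=0$ answers this.

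\begin{corollary}\label{zeta}
The zeta function of $\Delta$ is meromorphic on $\mathbb C$. Its pole at zero has order at most $\dep M$ for $n$ even, and at most $\max(\dep M-1,0)$ for $n$ odd. On a pseudomanifold with $n\ge4$, equality holds for an open and dense set of iterated cone-edge metrics.
\end{corollary}

Some restriction on $j$ in Theorem \ref{sharp} is necessary, see Remark \ref{low}. For iterated cone-edge metrics we leave open the order $j=3-n$ in the presence of codimension two strata. We do not treat other Dirac type operators, as \cite{AG} does. Nor do we treat the Friedrichs extension used in \cite{MV}, unless it comes from an admissible complex, as it does on functions. For individual singular coefficients in depth one, see \cite{Su,Sc}.

Our proof never describes the domain of $\Delta$. We use instead that the Hilbert complex \cite{BL} does not change with the metric, a viewpoint familiar from Lipschitz manifolds \cite{Hi}. As a result the trace of a function of $\Delta$ is a smooth functional of the metric in the supremum norm. Finite propagation speed, used as in \cite{CGT,AC}, makes this functional local. The scaling to the base point and the Singular Asymptotics Lemma of Br\"uning and Seeley \cite{BS1,BS3} then give an induction on the depth, as they do in \cite{HLV}. For Theorem \ref{sharp} we compute a second variation in rapidly oscillating directions. The flat model behind it is known from \cite{BV}, and its Taylor coefficients are the leading terms of the heat invariants in \cite{OPS}.

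In \S\ref{spaces} and \S\ref{ibc} we fix the geometric setting. In \S\ref{schatten} we prove a Schatten class estimate, and in \S\ref{calculus} the smoothness and locality just mentioned. Theorem \ref{main} is proved in \S\ref{expansion} and Theorem \ref{sharp} in \S\ref{optimal}. The Appendix contains the form of the Singular Asymptotics Lemma that we need.

\section{Smoothly stratified spaces and wedge metrics}\label{spaces}

We use the definitions of \cite{ALMP1,AG} and recall only what is needed. A compact smoothly stratified space $M$ has an open dense stratum $M_\reg$ and a resolution $\wM$, which is a compact manifold with corners. The depth of a stratum $Y$ is the largest $i$ for which there are distinct strata $M_\reg=Y_0,\dots,Y_i=Y$ with $Y_{k+1}\subset\overline{Y}_k$. We call $M$ a pseudomanifold if no stratum has codimension one.

Each point of a singular stratum $Y$ of dimension $b$ has a \emph{chart}. This identifies a neighborhood with an open subset of $\R^b\times C(F)$, where $C(F)$ is the infinite cone over a compact smoothly stratified space $F$ of depth $\dep Y-1$. We write $s\in\R^b$, and $x$ for the radial variable. Then $Y=\{x=0\}$, and $\{x>0\}$ meets only strata of smaller depth. In the chart, $\wM$ is an open subset of $\R^b\times[0,\infty)\times\widetilde F$, and the wedge (or incomplete edge) cotangent bundle is
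\begin{equation}\label{frame}
{}^wT^*M=\R^b\,ds\ \oplus\ \R\,dx\ \oplus\ x\cdot{}^wT^*F .
\end{equation}
Elements of the last summand are called \emph{link covectors}. Over $\{x=0\}$ this notion does not depend on the chart. At a regular point a chart is an ordinary coordinate system $s\in\R^n$.

\begin{definition}
A \emph{wedge metric} is a fibre metric on ${}^wTM$ which is smooth on $\wM$. It is an \emph{iterated cone-edge metric} if in suitable charts it has the form
\[
dx^2+g_Y(s)+x^2g_F(s)+O(x),
\]
where $g_F(s)$ is a smooth family of iterated cone-edge metrics on $F$, and $O(x)$ refers to the pointwise norm.
\end{definition}

Thus the higher order term is smooth on the resolution, as is implicit in \cite{HLV}. Any two wedge metrics are quasi-isometric.

We call a smooth function on $\wM$ \emph{tame} if it descends to $M$. Tame functions have bounded differential. Smooth functions of $(s,x)$ with compact support in a chart are tame, so there are tame partitions of unity.

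In a chart we use the maps
\[
\Phi_{y,r}(s,x,\theta)=(y+rs,rx,\theta),\qquad y\in\R^b,\ r>0,\ \theta\in F .
\]
By \eqref{frame} we may regard a wedge tensor as a smooth function of $(s,x)$ with values in sections over $\widetilde F$. Each summand of \eqref{frame} scales by $r$. Hence, for a wedge metric $g$ and a degree preserving endomorphism $A$ of $\Lambda^*({}^wT^*M)$,
\begin{equation}\label{scale}
r^{-2}\Phi_{y,r}^*g=g(y+rs,rx),\qquad \Phi_{y,r}^*A=A(y+rs,rx).
\end{equation}
The right hand sides are smooth up to $r=0$.

\section{Ideal boundary conditions}\label{ibc}

An \emph{ideal boundary condition} \cite{BL} is a graded space $\cD$ of $L^2$ forms, closed in the graph norm of $d$, with
\[
\cD_{\min}(d)\subset\cD\subset\cD_{\max}(d),\qquad d\cD\subset\cD .
\]
This notion depends only on the quasi-isometry class of the metric. Let $d^*$ be the Hilbert space adjoint of $d|_\cD$. Then $D=d+d^*$ is self-adjoint and $\|Du\|^2=\|du\|^2+\|d^*u\|^2$. The Hodge Laplacian is $\Delta=D^2$, and $\Delta_{r^2g}=r^{-2}\Delta_g$. If a bounded function $\phi$ with bounded differential preserves $\cD$, then it preserves $\dom D$, and $\|[D,\phi]\|\le\sup|d\phi|$.

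Two ideal boundary conditions \emph{agree} on an open set $U$ of a stratified space if they have the same elements with compact support in $U$. Any two agree on the regular part.

On a product, $\cD_1\hot\cD_2$ denotes the graph closure of the algebraic tensor product. For a product metric its Laplacian is $\Delta_1\otimes1+1\otimes\Delta_2$. Products of minimal conditions are minimal, and products of maximal conditions are maximal \cite{BL}. We write $\cD_{\R^b}$ for the unique ideal boundary condition on $\R^b$.

\begin{definition}\label{adm}
By induction on the depth, we call $\cD$ \emph{admissible} on $M$ if tame functions preserve it and every singular point has a chart in which $\cD$ agrees with $\cD_{\R^b}\hot\cD_C$. Here $\cD_C$ is an ideal boundary condition on $C(F)$ such that
\begin{enumerate}
\item $\cD_C$ is preserved by dilations and by functions in $C_c^\infty[0,\infty)$;
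\item on $\{x>0\}$ it agrees with $\cD_\R\hot\cD_F$, for an admissible $\cD_F$ on $F$.
\end{enumerate}
Such charts are called \emph{adapted}.
\end{definition}

In an adapted chart the maps $\Phi_{y,r}$ preserve the boundary condition. Composing with them, we may therefore take adapted charts to be arbitrarily small and still contain
\[
U_8,\qquad\text{where } U_R=\{|s|_\infty<R,\ x<R\}.
\]
An adapted chart of $F$ gives, by taking products, adapted charts of $M$ over $\{x>0\}$.

\begin{remark}
By the facts just recalled, $\cD_{\min}(d)$ and $\cD_{\max}(d)$ are admissible, with every chart adapted. Intermediate conditions arise from a subspace $W\subset H^{\dim F/2}(F,\cD_F)$. Let $\cD_C$ be the graph closure of the span of the forms $\alpha\wedge\omega$ of two kinds:
\begin{itemize}
\item $\alpha$ is a test form on $(0,\infty)$ and $\omega\in\cD_F$;
\item $\alpha$ is a test form on $[0,\infty)$ and $\omega\in\cD_F$ is closed with class in $W$.
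\end{itemize}
Then (1) and (2) hold. For isolated cones these are Cheeger's conditions \cite{Ch1}. In general they follow the pattern of the mezzoperversities of \cite{ALMP2}, but we do not carry out a comparison with the domains defined there.
\end{remark}

From now on $\cD$ is admissible, and all charts at singular points are adapted.

\section{Schatten class property of the resolvent}\label{schatten}

Let $\cC$ be the union of the Schatten classes $\cC_p$, $p<\infty$. It is an ideal, and $T\in\cC$ if and only if $TT^*\in\cC$. On any space put $R=(1+\Delta)^{-1/2}$. For the minimal and maximal complexes the following is due to \'Alvarez L\'opez and Calaza \cite{AC}.

\begin{proposition}\label{Sch}
For every wedge metric on $M$ we have $R\in\cC$.
\end{proposition}

We first show that the property is local and survives products with $\R^b$.

\begin{lemma}\label{transfer}
\begin{enumerate}
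\item Let two spaces share an open set $U$, on which their metrics are quasi-isometric and their boundary conditions agree. Let $\phi$ be a real function with bounded differential and compact support in $U$, preserving both conditions. If $\phi R\in\cC$ on the first space, then $\phi R'\in\cC$ on the second.
\item If $\phi R_Z\in\cC$ for a bounded real function $\phi$ on $Z$, and $\psi\in C_c^\infty(\R^b)$ is real, then $(\psi\otimes\phi)R_{\R^b\times Z}\in\cC$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) On the first space, $K=d^*R^2$ maps $L^2$ into $\cD$, and $dK+Kd=1-R^2$ on $\cD$. The operators $\phi K=(\phi R)(d^*R)$ and $K\phi=(d^*R)(\phi R)^*$ lie in $\cC$. With $K_\phi=\phi K\phi$ we get
\[
\phi^2=dK_\phi+K_\phi d+Q,\qquad
Q=\phi R^2\phi-(d\phi\wedge)K\phi+\phi K(d\phi\wedge)\in\cC .
\]
This identity involves only forms supported in $U$, so it also holds on the second space. There $R'd$ and $dR'$ are bounded. Hence $R'\phi^2R'\in\cC$.

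(2) We have $R_{\R^b\times Z}^2\le R_{\R^b}\otimes R_Z$, and $\psi R_{\R^b}\psi\otimes\phi R_Z\phi\in\cC$.
\end{proof}

Fix, for the rest of the paper, a non-increasing $\chi\in C_c^\infty[0,2)$ with $\chi=1$ on $[0,1]$.

\begin{lemma}\label{cone}
Give $C(F)$ the metric $dx^2+x^2g_F$ and a condition $\cD_C$ as in Definition \ref{adm}. If $R_F\in\cC$, then $\chi R\in\cC$ on $C(F)$.
\end{lemma}

\begin{proof}
\emph{Step 1. A Poincar\'e inequality.} We claim that
\begin{equation}\label{poinc}
\|u\|\le C\|Du\|\qquad\text{for }u\in\dom D\text{ supported in }\{x\le2\}.
\end{equation}
Let $P$ be the harmonic projection on $F$, and let $K=d_F^*\Delta_F^{-1}(1-P)$. On $u=u_0+dx\wedge u_1$ set
\[
Pu=Pu_0+dx\wedge Pu_1,\qquad Ku=Ku_0-dx\wedge Ku_1 .
\]
Components of degree $k$ on $F$ carry the weight $x^{\dim F-2k}$. So $P$ is an orthogonal projection and $\|Ku\|\le C\|xu\|$.

If $u\in\cD_C$ has compact support in $\{x>0\}$, approximation by elementary tensors gives $Ku\in\cD_C$ and
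\[
dKu+Kdu=(1-P)u .
\]
For general $u\in\cD_C$ with compact support, apply this to $(1-\chi(x/r))u$. The error $K(d\chi(x/r)\wedge u)$ has norm at most $C\|u\|_{L^2(x\le2r)}$, which tends to zero with $r$. So the same conclusion holds. For $u$ as in \eqref{poinc} we obtain
\[
\|(1-P)u\|^2=\langle Ku,d^*u\rangle+\langle Kdu,u\rangle\le C\|u\|\,\|Du\| .
\]

Next let $\omega$ be a unit harmonic $k$-form on $F$, and put $c=\dim F/2-k$. Let $v=x^c\langle u_i,\omega\rangle_F$ with $i=0$ or $1$. Testing $du$ and $d^*u$ against forms supported in $\{x>0\}$ gives
\[
v'+\gamma v/x=w,\qquad \|w\|_{L^2(dx)}\le\|Du\|,
\]
where $\gamma=-c$ for $i=0$ and $\gamma=c$ for $i=1$. If $\gamma<1/2$, then $v(x)=-\int_x^2(y/x)^\gamma w(y)\,dy$. If $\gamma\ge1/2$, then $v(x)=\int_0^x(y/x)^\gamma w(y)\,dy$, because $x^{-\gamma}\notin L^2(0,2)$. Both kernels are Hilbert--Schmidt on $(0,2)$. As $P$ has finite rank on $F$, we get $\|Pu\|\le C\|Du\|$. This proves \eqref{poinc}.

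\emph{Step 2. Decay at the tip.} We use the hole-filling device of \cite{Wi}. Let $\|u\|^2+\|Du\|^2\le1$ and $\mu(r)=\|u\|^2_{L^2(x\le r)}$. The dilated form of \eqref{poinc}, applied to $\chi(x/r)u$, gives
\[
\mu(r)\le Cr^2+C\big(\mu(2r)-\mu(r)\big).
\]
Thus $\mu(r)\le\frac{C}{C+1}\mu(2r)+r^2$. By iteration, $\|\chi(2^Nx)R\|\le C2^{-\delta N}$ for some $\delta>0$.

\emph{Step 3. Summation over scales.} Let $\phi(x)=\chi(x)-\chi(2x)$. Lemma \ref{transfer}, applied with $\R\times F$, gives $\phi R\in\cC_p$ for some $p\ge1$. By dilation, $\phi(2^ix)R$ is unitarily equivalent to $\phi(x)(1+4^i\Delta)^{-1/2}$. For $i\ge0$ its $\cC_p$ norm is therefore at most that of $\phi R$. Since
\[
\chi(x)=\chi(2^Nx)+\sum_{i=0}^{N-1}\phi(2^ix),
\]
the $k$-th singular value of $\chi R$ is at most $C2^{-\delta N}+CNk^{-1/p}$ for every $N\geq1$. Take $N$ of size $\log k$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Sch}]
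We use induction on the depth. By Lemmas \ref{cone} and \ref{transfer}, we have $\psi(s)\chi(x)R\in\cC$ in every chart, for $\psi$ supported near the origin. At regular points we compare with $\R^n$. Finitely many such cutoffs have a sum bounded below on $M$.
\end{proof}

\section{Smoothness and locality of the functional calculus}\label{calculus}

Let $\cF$ be the Fr\'echet space of real even Schwartz functions. For $f\in\cF$ the operator $f(D)$ depends only on $\Delta$. The space $L^2$, as a topological vector space, does not depend on the metric.

\begin{proposition}\label{smooth}
The map $(g,f)\mapsto f(D_g)$, with values in the trace class, is smooth. Here $f\in\cF$, and $g$ ranges over the continuous fibre metrics on ${}^wTM$, with the supremum norm.
\end{proposition}

\begin{proof}
Fix a reference wedge metric. The inner product of $g$ is $\langle B\,\cdot,\cdot\rangle$, where the positive invertible operator $B$ depends smoothly on $g$ in norm. If $V$ is a closed subspace with reference projection $P_V$, its $B$-orthogonal projection is
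\[
P_V^B=(P_VB|_V)^{-1}P_VB .
\]
This is smooth in $B$.

By Proposition \ref{Sch}, the range $X$ of $d$ is closed and has finite codimension in $Z=\ker d$. Moreover the reference operator $G=d^*\Delta^{-1}$, extended by zero on $\ker\Delta$, lies in $\cC_N$ for some integer $N$. It satisfies $dGv=v$ for $v\in X$. Put
\[
G_B=(1-P_Z^B)\,G\,P_X^B,\qquad J_B=G_B+B^{-1}G_B^*B,\qquad H_B=P_Z^B-P_X^B .
\]
Then $G_B$ is the generalized inverse of $d$ for the inner product of $g$. Hence $J_B$ vanishes on $\ker D_g$ and inverts $D_g$ on its orthogonal complement. It is a smooth function of $B$ with values in $\cC_N$.

The harmonic projection $H_B$ is smooth in trace norm. Indeed $H_B=H_BH_1P_Z^B$, and $H_1$ has finite rank. Finally,
\[
f(D_g)=f(0)H_B+J_B^N\,\varphi(J_B),\qquad \varphi(t)=t^{-N}f(1/t).
\]
The function $\varphi\in C^\infty(\R)$ depends linearly and continuously on $f$. The operator $B^{1/2}J_BB^{-1/2}$ is bounded and self-adjoint for the reference metric. Cutting off $\varphi$ and writing it as a Fourier integral shows that $\varphi(J_B)$ is smooth in operator norm.
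\end{proof}

\begin{lemma}\label{local}
Let two compact stratified spaces with admissible conditions share an open set $U$, on which the metrics and the boundary conditions agree. Let $\phi$ be tame and compactly supported in $U$, with $\phi=1$ near a compact set $K$ and $|d\phi|\le1/\delta$. If $\supp\widehat f\subset(-\delta,\delta)$, then
\[
1_Kf(D)1_K=1_Kf(D')1_K .
\]
\end{lemma}

\begin{proof}
Let $u$ be a test form supported in $\{\phi=1\}$, and let $v(t)=e^{-\lambda\phi}e^{itD}u$ with $\lambda>0$. The commutator bound gives $|\partial_t\|v\|^2|\le2\lambda\delta^{-1}\|v\|^2$. Hence
\[
\|v(t)\|\le e^{-\lambda(1-|t|/\delta)}\|u\| .
\]
Letting $\lambda\to\infty$ shows that $e^{itD}u$ is supported in $\supp\phi$ for $|t|<\delta$. A cutoff argument shows that $\dom D$ and $\dom D'$ have the same elements with compact support in $U$. So $e^{itD}u$ also solves the equation for $D'$, and it equals $e^{itD'}u$. Now integrate against $\widehat f$.
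\end{proof}

\section{Expansion of the trace on a smoothly stratified space}\label{expansion}

Let $P$ be a compact cube of parameters. Let $\kappa_j\ge-1$ be integers, equal to $-1$ for $j<-n$. A smooth function $T(p,h)$, $h>0$, \emph{has an expansion of type} $(\kappa_j)$ if there are $a_{j\ell}\in C^\infty(P)$ with
\[
\partial_p^\alpha\Big(T-\sum_{j<N}\sum_{\ell=0}^{\kappa_j}a_{j\ell}(p)\,h^j\log^\ell h\Big)=O(h^{N-1/2})\qquad(h\to0),
\]
uniformly in $p$, for all $N$ and $\alpha$. For open $U\subset M$ define $\kappa_j(U)$ by \eqref{kappa}, using only the strata which meet $U$.

\subsection{Functions with compactly supported Fourier transform}

\begin{proposition}\label{band}
Let $g$, $A$ and $f$ depend smoothly on $p\in P$, where
\begin{itemize}
\item $g$ is a wedge metric;
\item $A$ is a degree preserving endomorphism, smooth on $\wM$ and supported over a fixed compact subset of an open set $U\subset M$;
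\item $f\in\cF$, and $\widehat f$ is supported in a fixed compact set.
\end{itemize}
Then $T(h)=\tr\big(Af(hD_g)\big)$ has an expansion of type $(\kappa_j(U))$.
\end{proposition}

\begin{proof}
We use induction on the largest depth of a stratum meeting $U$. By a partition of unity we may assume that $U=U_8$ is a chart and that $A$ is supported in $U_1$.

Suppose first that the chart is centered on a singular stratum $Y$ of dimension $b$. Let $\rho(x)=-x\chi'(x)\ge0$. Choose an even $\psi\ge0$ in $C_c^\infty(|s|_\infty<1)$ with integral one. Choose a cutoff $0\le\beta(s,x)\le1$ which equals one on $U_3$ and has compact support in $U_4$. For $|y|_\infty\le2$ and $0\le r\le1$ put
\[
g_{y,r}=\beta\,g(y+rs,rx)+(1-\beta)g,\qquad A_{y,r}=A(y+rs,rx).
\]
The $g_{y,r}$ form a smooth family of wedge metrics on $M$ itself. Write $D_{y,r}$ for the corresponding operators.

For $0<r_0\le1$ we have, on $U_1$,
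\[
1=r_0^{-b}\!\int\psi\Big(\frac{s-y}{r_0}\Big)\chi\Big(\frac x{r_0}\Big)dy
+\int_{r_0}^1r^{-b}\!\int\psi\Big(\frac{s-y}{r}\Big)\rho\Big(\frac xr\Big)dy\,\frac{dr}r .
\]
By \eqref{scale}, $\Phi_{y,r}$ is an isometry from $(U_3,r^2g_{y,r})$ onto an open subset of $(M,g)$. It preserves the boundary condition. Choose $\varepsilon>0$ so small that Lemma \ref{local} applies with $K=\overline U_2\subset U_3$ to all metrics $g_{y,r}$ and all functions $f(\eta\,\cdot)$, $\eta\le\varepsilon$. Multiply the partition above by $A$, take $r_0=h/\varepsilon$, and pull back each term by $\Phi_{y,r}$. For $h\le\varepsilon$ we obtain the exact identity
\begin{equation}\label{rec}
T(h)=\Big(\frac h\varepsilon\Big)^{-b}V\Big(\frac h\varepsilon\Big)+\int_{h/\varepsilon}^1r^{-b}S\Big(r,\frac hr\Big)\frac{dr}r,
\end{equation}
where
\begin{align*}
V(r)&=\int\tr\big(\psi\chi A_{y,r}\,f(\varepsilon D_{y,r})\big)\,dy,\\
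S(r,\eta)&=\int\tr\big(\psi\rho A_{y,r}\,f(\eta D_{y,r})\big)\,dy .
\end{align*}

By Proposition \ref{smooth}, $V$ is smooth on $P\times[0,1]$. So the first term of \eqref{rec} contributes only powers $h^j$ with $j\ge-b$, and no logarithms.

The function $\psi\rho$ has compact support in $U'=U\cap\{x>0\}$, which meets only strata of smaller depth. By induction, with parameters $(p,y,r)$, the function $S$ has an expansion of type $(\kappa_j(U'))$. Lemma \ref{SAL} now expands the second term of \eqref{rec}. The resulting type is as claimed, because
\begin{align*}
\kappa_j(U)&=\kappa_j(U')&&\text{for }j<-b,\\
\kappa_j(U)&\ge\kappa_j(U')+1\ge0&&\text{for }j\ge-b .
\end{align*}

In a regular chart there is no variable $x$, and the same argument gives
\begin{equation}\label{regular}
T(h)=\Big(\frac h\varepsilon\Big)^{-n}V\Big(\frac h\varepsilon\Big),\qquad
V(r)=\int\tr\big(\psi A_{y,r}f(\varepsilon D_{y,r})\big)\,dy .
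\end{equation}
Here $V$ is defined and smooth for $-1\le r\le1$. On $U_3$ the reflection $s\mapsto-s$ takes $g_{y,r}$ to $g_{y,-r}$ and $\psi A_{y,r}$ to $\psi A_{y,-r}$. By Lemma \ref{local}, $V$ is even. So only powers $h^{-n+2i}$ occur. This settles regular charts and starts the induction.
\end{proof}

\subsection{General Schwartz functions}

\begin{theorem}\label{schwartz}
Let $g$ and $A$ be as in Proposition \ref{band}, and let $f\in\cF$ be arbitrary. For each $p$, the trace $\tr(Af(hD_g))$ has an expansion of type $(\kappa_j(U))$. Its coefficients are smooth in $p$.
\end{theorem}

\begin{proof}
Define $f^\flat$ and $f_r$ by
\[
\widehat{f^\flat}(\xi)=\chi(|\xi|)\widehat f(\xi),\qquad \widehat{f_r}(\xi)=r^{-1}\rho(|\xi|)\widehat f(\xi/r).
\]
Then $f=f^\flat+\int_0^1f_r(\cdot/r)\,dr/r$. Since $\rho$ is supported in $[1,2]$, the family $f_r\in\cF$ is smooth on $[0,1]$ and vanishes to infinite order at $r=0$. With $S(r,\eta)=\tr(Af_r(\eta D))$ we have
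\[
\tr\big(Af(hD)\big)=\tr\big(Af^\flat(hD)\big)+\int_0^1S(r,h/r)\,\frac{dr}r .
\]
Proposition \ref{band} expands the first term.

For $\eta\ge1$, Proposition \ref{Sch} gives $S=O(r^N)$ uniformly, for every $N$. So the range $r\le h$ contributes $O(h^N)$ for every $N$. For $\eta\le1$, Proposition \ref{band} and Taylor's formula in $r$ give
\[
S(r,\eta)=\sum_{j<N}\sum_{\ell\le\kappa_j(U)}u_{j\ell}(r)\,\eta^j\log^\ell\eta+O(r^N\eta^{N-1/2}),
\]
where the $u_{j\ell}$ are smooth in $(p,r)$ and flat at $r=0$. The integral therefore equals
\[
\sum_{j<N}\sum_{\ell\le\kappa_j(U)}h^j\int_0^1u_{j\ell}(r)\,r^{-j}\log^\ell(h/r)\,\frac{dr}r+O(h^{N-1/2}).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\Pi$ be the projection onto the forms of the chosen degree, or the identity. Theorem \ref{schwartz} with $A=\Pi$ and $f(\lambda)=e^{-\lambda^2}$ gives the heat expansion. Since $\kappa_{-n}=0$, we have $\tr e^{-t\Delta}=O(t^{-n/2})$ as $t\to0$. Hence for $2m>n$,
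\[
\tr(\Delta+z^2)^{-m}=\frac1{\Gamma(m)}\int_0^\infty t^{m-1}e^{-tz^2}\tr e^{-t\Delta}\,dt<\infty .
\]
Termwise integration gives the resolvent expansion, with
\begin{equation}\label{top}
c_{j\kappa_j}=(-1)^{\kappa_j}\frac{\Gamma(m+j/2)}{\Gamma(m)}\,a_{j\kappa_j}.\qedhere
\end{equation}
\end{proof}

\section{Optimality of the logarithmic powers}\label{optimal}

Let $M$ be a pseudomanifold with $n\ge2$. Fix $j$ with $q:=n+j\ge3$ and $\kappa_j\ge0$. Let $\iota\in\{0,1\}$ be the parity of $q$, and let $\Pi$ be as above.

For a smooth function $W$ on $[0,\infty)$ with even Taylor series at zero and growth $O(\tau^2)$, put
\[
\cM[W]=\frac{W^{(q)}(0)}{q!}\quad(q\text{ even}),\qquad
\cM[W]=\fp\int_0^\infty\tau^{-q}W(\tau)\frac{d\tau}\tau\quad(q\text{ odd}).
\]
The finite part is defined in the Appendix. In both cases $\cM$ annihilates $1$ and $\tau^2$, and
\begin{equation}\label{hom}
\cM[W(c\,\cdot)]=c^q\cM[W]\qquad(c>0).
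\end{equation}

\subsection{The flat model}

Let $f\in\cF$ have compactly supported Fourier transform. For $\tau>0$ consider the metric $ds^2+t\cos(\tau s_1)\,ds_2^2$ on a torus whose side lengths are multiples of $2\pi/\tau$. Let $W(\tau)$ be the second $t$-derivative at $t=0$ of $\tr\Pi f(D)$, divided by the Euclidean volume. By Lemma \ref{local} this is the same for all large tori.

\begin{lemma}\label{flat}
One can choose $f$ so that $w:=\cM[W]\ne0$.
\end{lemma}

\begin{proof}
The torus is the product of a two-torus and a flat factor. On a two-torus the spectra on $1$-forms and on $2$-forms consist of two copies and one copy of the spectrum on functions. So the trace is $\operatorname{rank}\Pi$ times the trace on functions.

Let $\zeta$ be the Fourier variable and $a=(1+t\cos\tau s_1)^{1/4}$. The scalar Laplacian is unitarily equivalent to
\[
-\partial_1^2+\frac{a''}a+a^{-4}\zeta_2^2+\sum_{i>2}\zeta_i^2=\Delta_0+tV_1+t^2V_2+O(t^3).
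\]
Here $V_1=-(\tau^2/4+\zeta_2^2)\cos\tau s_1$, and $V_2$ has mean value $\tau^2/32+\zeta_2^2/2$.

Write $f(\lambda)=\varphi(\lambda^2)$. By second order perturbation theory, the second derivative of the scalar trace is
\[
2\sum_k\varphi'(\lambda_k)(V_2)_{kk}+\sum_{k,l}|(V_1)_{kl}|^2\int_0^1\varphi''\big(\alpha\lambda_l+(1-\alpha)\lambda_k\big)\,d\alpha ,
\]
where the $\lambda_k$ are the eigenvalues of $\Delta_0$. Let the torus grow, and use
\[
\alpha|\zeta+\tau e_1|^2+(1-\alpha)|\zeta|^2=|\zeta+\alpha\tau e_1|^2+\alpha(1-\alpha)\tau^2 .
\]
For some constants $c_0,c_1$ this gives
\begin{multline*}
\frac{W(\tau)}{\operatorname{rank}\Pi}=c_0+c_1\tau^2\\
+\frac1{2(2\pi)^n}\int_0^1\!\!\int_{\R^n}\Big(\frac{\tau^2}4+\zeta_2^2\Big)^2\varphi''\big(|\zeta|^2+\alpha(1-\alpha)\tau^2\big)\,d\zeta\,d\alpha .
\end{multline*}
Put $E(u)=(2\pi)^{-n}\int\varphi(|\zeta|^2+u)\,d\zeta$. After integration by parts in $\zeta_2$, the last term becomes
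\[
\frac12\int_0^1\Big(\frac{\tau^4}{16}E''-\frac{\tau^2}4E'+\frac34E\Big)\big(\alpha(1-\alpha)\tau^2\big)\,d\alpha .
\]

Let $\sigma=q/2>1$ and $E_q=\cM[E(\tau^2)]$. By \eqref{hom} and its derivatives in $c$, the functional $\cM$ takes this term to
\begin{multline*}
\frac{E_q}2\Big(\frac{\sigma(\sigma-1)}{16}B(\sigma-1,\sigma-1)-\frac\sigma4B(\sigma,\sigma)+\frac34B(\sigma+1,\sigma+1)\Big)\\
=\frac{E_q}2\,\sigma(\sigma-1)\,B(\sigma+1,\sigma+1),
\end{multline*}
where $B$ is the beta function. The $\alpha$-integrals converge absolutely because $\sigma>1$.

It remains to make $E_q\ne0$. This is a continuous linear functional of $f\in\cF$. For $f(\lambda)=e^{-\lambda^2}$ it equals $(4\pi)^{-n/2}$ times $(-1)^\sigma/\sigma!$ for $q$ even, and times $\frac12\Gamma(-\sigma)$ for $q$ odd. Functions with compactly supported Fourier transform are dense in $\cF$.
\end{proof}

We fix such an $f$.

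\subsection{Oscillating perturbations at a corner}

Let $M_\reg=Y_0,Y_1,\dots,Y_L$ be strata with
\[
Y_{i+1}\subset\overline Y_i,\qquad \dep Y_i=i,\qquad \dim Y_i\ge-j,\qquad L\ge\iota .
\]
Take a chart at $Y_L$, then a chart of its link at a point of $Y_{L-1}$, and so on. The link $F_1$ of $Y_1$ is a closed manifold of positive dimension, on which we finally take local coordinates $\theta_1,\theta_2,\dots$. This gives a product coordinate patch $\Omega\subset\wM$ with boundary defining functions $x_1,\dots,x_L$. For $L=0$, let $\Omega$ be a coordinate patch in $M_\reg$ with coordinates $\theta_i$.

For $1\le i\le L$ split $j+\dim Y_i=k_i'+k_i''$ into nonnegative integers. Let $A\in C^\infty(\wM)$ and $\phi',\phi''\in C_c^\infty(\Omega)$ be nonnegative. Let $e$ be a smooth wedge covector field on $\Omega$ which, on $\supp A$, has length one and is orthogonal to $x_1\cdots x_L\,d\theta_1$. For $\xi\ge1$ define
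\[
\gamma'=\phi'\,x_1^{k_1'}\cdots x_L^{k_L'}\cos(\xi\theta_1)\,e\otimes e ,
\]
and define $\gamma''$ in the same way from $\phi''$ and the $k_i''$. Put
\[
H_\xi(h)=\partial_{t'}\partial_{t''}\big|_{t'=t''=0}\tr\big(A\Pi f(hD_{g+t'\gamma'+t''\gamma''})\big).
\]
This expression is linear in each of $A,\gamma',\gamma''$, and has an expansion by Proposition \ref{band}. We use two facts repeatedly.
\begin{itemize}
\item By Proposition \ref{smooth}, $H_\xi(h)$ is bounded uniformly in $\xi$ for $h$ in compact subsets of $(0,\infty)$.
\item By Lemma \ref{local}, for small $h$ it depends only on the data near $\supp A$. It vanishes for small $h$ if $A$ and $\gamma'$ have disjoint supports in $M$.
\end{itemize}
All limits below are uniform when the data vary in a smooth compact family.

\begin{lemma}\label{interior}
Let $L=0$, with $q$ of either parity, and put
\[
\Lambda=\int A\phi'\phi''|d\theta_1|^q\,d\mathrm{vol}_g .
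\]
For $q$ even, the coefficient of $h^j$ in $H_\xi$ is $\xi^q(w\Lambda+o(1))$ as $\xi\to\infty$. For $q$ odd and any $\varepsilon>0$, the same holds for $\fp\int_0^\varepsilon h^{-j}H_\xi(h)\,dh/h$.
\end{lemma}

\begin{proof}
We may assume that $A$ is supported in a small regular chart in which $\theta_1$ is an affine function of $s$. We may also shrink $\varepsilon$, since this changes the integral by $O(1)$. The map $\Phi_{y,r}$ turns $\cos(\xi\theta_1)$ into $\cos(\xi\theta_1(y)+\xi r\,d\theta_1(s))$. So \eqref{regular} gives
\[
h^nH_\xi(h)=\int G\big(y,h,\xi h,\xi\theta_1(y)\big)\,dy,\qquad h\le\varepsilon .
\]
By Proposition \ref{smooth}, $G(y,h,\tau,\omega)$ is smooth up to $h=\tau=0$ and bounded uniformly in $\tau\ge0$. It is $2\pi$-periodic in $\omega$ and compactly supported in $y$.

At $h=0$ all coefficients are frozen at $y$, and averaging in $\omega$ amounts to averaging over translations. Comparison with the flat model by Lemma \ref{local} therefore gives
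\[
\frac1{2\pi}\int_0^{2\pi}G(y,0,\tau,\omega)\,d\omega=(A\phi'\phi'')(y)\,W\big(\tau|d\theta_1|_{g(y)}\big)\sqrt{\det g(y)} .
\]

Put $G_\xi(\tau)=(\tau/\xi)^nH_\xi(\tau/\xi)$. These functions are uniformly bounded on $[0,\varepsilon\xi]$ and have even Taylor series at zero. By the Riemann--Lebesgue lemma they converge in $C^\infty_{\mathrm{loc}}[0,\infty)$ to
\[
G_\infty(\tau)=\int A\phi'\phi''\,W(\tau|d\theta_1|)\,d\mathrm{vol}_g .
\]
Now $h^{-j}H_\xi(h)=h^{-q}G_\xi(\xi h)$. In both cases the quantity in question, divided by $\xi^q$, thus tends to $\cM[G_\infty]$. By \eqref{hom} this equals $w\Lambda$.
\end{proof}

\begin{proposition}\label{corner}
Let $C_\xi$ be the coefficient of $h^j\log^{L-\iota}h$ in $H_\xi$. Then
\[
\lim_{\xi\to\infty}\xi^{-q}C_\xi=\frac{(-1)^{L-\iota}}{(L-\iota)!}\,w\Lambda ,
\]
where $\Lambda\ge0$ is continuous in smooth families of data. Moreover $\Lambda>0$ unless $A\phi'\phi''$ vanishes identically on $\Omega\cap\{x_1=\dots=x_L=0\}$.
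\end{proposition}

\begin{proof}
We use induction on $L$. For $L=0$ we have $\iota=0$, and this is Lemma \ref{interior}.

Let $L\ge1$. By locality we may assume that $A$ is supported in the chart at $Y_L$. By Proposition \ref{band}, parts of $A$ supported away from $Y_L$ contribute at most $\log^{L-1-\iota}h$ at order $h^j$. After a partition of unity, a translation and a dilation, we may thus assume that $A$ is supported in $U_1$.

Apply \eqref{rec} to $g+t'\gamma'+t''\gamma''$, with $x=x_L$ and $b=\dim Y_L$. The number $\varepsilon$ can be chosen independently of $\xi$. On $U_3$ we have
\[
r^{-2}\Phi_{y,r}^*\gamma'=r^{k_L'}\,\widetilde\gamma'_{y,r},
\]
with $\widetilde\gamma'_{y,r}$ smooth up to $r=0$ and bounded uniformly in $\xi$. The same holds for $\gamma''$. We extend these tensors to $M$ by multiplying with $\beta$. Since $k_L'+k_L''-b=j$, bilinearity gives
\[
H_\xi(h)=\Big(\frac h\varepsilon\Big)^j\widetilde V\Big(\frac h\varepsilon\Big)+\int_{h/\varepsilon}^1r^j\widetilde S\Big(r,\frac hr\Big)\frac{dr}r .
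\]
Here $\widetilde V$ and $\widetilde S$ are the mixed second derivatives of the traces defining $V$ and $S$, in the directions $\widetilde\gamma'_{y,r}$ and $\widetilde\gamma''_{y,r}$. By Proposition \ref{smooth}, $\widetilde V(0)=O(1)$ as $\xi\to\infty$.

We have $\widetilde S(0,\eta)=\int H_\xi^y(\eta)\,dy$, where $H_\xi^y$ belongs to the data
\[
g_{y,0},\qquad\psi\rho A_{y,0},\qquad\widetilde\gamma'_{y,0},\qquad\widetilde\gamma''_{y,0}.
\]
As $\rho$ vanishes near $x_L=0$, we may cut off the two tensors there without changing $H^y_\xi(\eta)$ for small $\eta$. These data are then of the original kind, for the chain $Y_0,\dots,Y_{L-1}$. The product $A\phi'\phi''$ has been replaced by
\begin{equation}\label{weight}
\psi(s)\,\rho(x_L)\,x_L^{j+b}\,(A\phi'\phi'')(y,0,\cdot).
\end{equation}

Now apply Lemma \ref{SAL} with $-j$ in place of $b$. If $L-\iota\ge1$, it gives
\[
C_\xi=-\frac1{L-\iota}\int C_\xi^y\,dy ,
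\]
and we use the induction hypothesis. If $L=\iota=1$, it gives
\[
C_\xi=\varepsilon^{-j}\widetilde V(0)+\int\Big(\fp\int_0^\varepsilon\eta^{-j}H^y_\xi(\eta)\frac{d\eta}\eta\Big)dy ,
\]
and we use Lemma \ref{interior}. In either case $\Lambda=\int\Lambda^y\,dy$. The positivity statement follows from \eqref{weight}.
\end{proof}

\subsection{Conclusion of the proofs}

\begin{proof}[Proof of Theorem \ref{sharp}]
By \eqref{top} it suffices to consider $a_{j\kappa_j}$.

\emph{Openness.} This coefficient is smooth along smooth curves of wedge metrics. Every convergent sequence in a Fr\'echet space has a subsequence which lies, together with its limit, on a smooth curve \cite[2.8]{KM}. So the coefficient is continuous.

\emph{Reduction to $f$.} Let $a_{j\kappa_j}(f)$ be the corresponding coefficient of $\tr\Pi f(hD)$. Let $\widetilde f(\nu)=\int_0^\infty f(h)h^{\nu-1}dh$, and let $\zeta_\Delta$ be the zeta function. For large $\operatorname{Re}\nu$,
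\[
\int_0^\infty h^{\nu-1}\big(\tr\Pi f(hD)-f(0)\dim\ker\Delta\big)\,dh=\widetilde f(\nu)\,\zeta_\Delta(\nu/2).
\]
The same holds for the Gaussian, with $\frac12\Gamma(\nu/2)$ in place of $\widetilde f$. Since $f$ is even, $\mu(\nu)=2\widetilde f(\nu)/\Gamma(\nu/2)$ is entire, and $\mu(0)=f(0)$. Comparing the poles at $\nu=-j$ gives
\[
a_{j\kappa_j}(f)=\mu(-j)\,a_{j\kappa_j}.
\]
So it suffices to make $a_{j\kappa_j}(f)$ nonzero.

\emph{Density.} Let $g$ be given. By \eqref{kappa} there is a chain as above with $L-\iota=\kappa_j$. Take $A=1$, and take $\phi'=\phi''$ not identically zero on the corner. Obtain $e$ by orthonormalizing a covector $e_0$ against $x_1\cdots x_L\,d\theta_1$, where
\[
e_0=\begin{cases}x_1\cdots x_L\,d\theta_2,&L=0\text{ or }\dim F_1\ge2,\\ x_2\cdots x_L\,dx_1,&\dim F_1=1.\end{cases}
\]
By Proposition \ref{corner}, $C_\xi\ne0$ for large $\xi$. Fix such a $\xi$. The coefficient $a_{j\kappa_j}(f)$ of the metric $g+t'\gamma'+t''\gamma''$ then has a nonzero mixed derivative at $t'=t''=0$. So it is nonzero for some arbitrarily small $(t',t'')$.

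\emph{Cone-edge metrics.} Suppose that $g$ is an iterated cone-edge metric. The supports of $\gamma'$ and $\gamma''$ meet no singular stratum outside the chain. At $Y_2,\dots,Y_L$ the covector $e$ is a link covector. If $\dim F_1\ge2$, it is one at $Y_1$ as well. If $\dim F_1=1$ and $q\ge4$, then $j+\dim Y_1=q-2\ge2$. We then choose $k_1',k_1''\ge1$, so that $\gamma'$ and $\gamma''$ vanish on $\{x_1=0\}$.

In these cases the perturbation changes, to leading order at each stratum, only the link metric. The same argument applies within the links. Hence the perturbed metrics are again iterated cone-edge metrics.
\end{proof}

\begin{proof}[Proof of Corollary \ref{zeta}]
By the Mellin transform, $\Gamma\cdot\zeta_\Delta$ is meromorphic, with a pole of order at most $\max(\kappa_0,0)+1$ at zero. If $\kappa_0\ge1$, this order is attained exactly when $a_{0\kappa_0}\ne0$. Now use \eqref{kappa} and Theorem \ref{sharp} with $j=0$.
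\end{proof}

\begin{remark}\label{low}
On a pseudomanifold, the coefficient at order $j=-n$ is a positive multiple of the volume, and there is no term at order $1-n$. At order $2-n$ we have $\kappa_j=1$ if there is a stratum of codimension two, but no iterated cone-edge metric attains this bound. Indeed, at such a stratum $g_{y,0}$ is flat on $U_3$. So $S(0,\eta)$ is a multiple of $\eta^{-n}$ for small $\eta$, and Lemma \ref{SAL} shows that the logarithmic coefficient vanishes.
\end{remark}

\appendix
\section{The Singular Asymptotics Lemma with parameters}

The following is a variant of the lemma of Br\"uning and Seeley \cite{BS1}; compare the Appendix of \cite{HLV}. We write $\fp\int_0^\varepsilon$ for the constant term in the expansion of $\int_\delta^\varepsilon$ as $\delta\to0$.

\begin{lemma}\label{SAL}
Let $b\le n$ be an integer. Let $S(r,\eta)$, which may also depend on $p\in P$, be smooth for $0\le r\le1$ and $0<\eta\le\varepsilon$. Assume that it has an expansion of type $(\kappa_j)$ in $\eta$, with parameters $(p,r)$ and coefficients $u_{j\ell}(r)$. Then
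\[
I(h)=\int_{h/\varepsilon}^1r^{-b}S(r,h/r)\,\frac{dr}r
\]
has an expansion of type $(\kappa_j')$, where $\kappa_j'=\kappa_j$ for $j<-b$ and $\kappa_j'=\kappa_j+1$ for $j\ge-b$. For $j=-b$ the coefficient of $h^j\log^{\kappa_j+1}h$ is
\[
-\frac{u_{j\kappa_j}(0)}{\kappa_j+1}\quad\text{if }\kappa_j\ge0,\qquad
\fp\int_0^\varepsilon\eta^{-j}S(0,\eta)\frac{d\eta}\eta\quad\text{if }\kappa_j=-1 .
\]
\end{lemma}

\begin{proof}
Fix $N>-b$. By Taylor's formula,
\[
S(r,\eta)=\sum_{k<N+b}r^kS_k(\eta)+r^{N+b}\widetilde S(r,\eta),
\]
where $S_k$ and $\widetilde S$ have expansions of type $(\kappa_j)$. The $k$-th term contributes
\[
h^{k-b}\int_h^\varepsilon\eta^{b-k}S_k(\eta)\frac{d\eta}\eta .
\]
Insert the expansion of $S_k$ up to order $N$. Its remainder is integrable at zero, because $b-k+N\ge1$. Up to $O(h^{N-1/2})$ we obtain the following terms:
\begin{itemize}
\item $h^{k-b}$ times the finite part of the integral over $(0,\varepsilon)$;
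\item for $j\ne k-b$, the power $h^j$ times a polynomial in $\log h$ of degree at most $\kappa_j$;
\item for $j=k-b$, the term $-h^j(\ell+1)^{-1}\log^{\ell+1}h$ from each term $\eta^j\log^\ell\eta$.
\end{itemize}
If $\widetilde u_{j\ell}$ are the coefficients of $\widetilde S$, the last term of Taylor's formula contributes
\[
\sum_{j<N}\sum_{\ell\le\kappa_j}h^j\int_0^1r^{N-j}\,\widetilde u_{j\ell}(r)\log^\ell(h/r)\,\frac{dr}r+O(h^{N-1/2}).
\]
So the degree in $\log h$ can rise only at $j=k-b$ with $k\ge0$. At $j=-b$ only $k=0$ contributes to this rise, which gives the stated coefficient. The same estimates apply to all derivatives in $p$.
\end{proof}

\begin{thebibliography}{ALMP2}

\bibitem[AG]{AG} P. Albin and J. Gell-Redman, \emph{The index formula for families of Dirac type operators on pseudomanifolds}, J. Differential Geom. 125 (2023); arXiv:1712.08513.

\bibitem[ALMP1]{ALMP1} P. Albin, E. Leichtnam, R. Mazzeo and P. Piazza, \emph{The signature package on Witt spaces}, Ann. Sci. \'Ec. Norm. Sup\'er. 45 (2012); arXiv:1112.0989.

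\bibitem[ALMP2]{ALMP2} P. Albin, E. Leichtnam, R. Mazzeo and P. Piazza, \emph{Hodge theory on Cheeger spaces}, J. Reine Angew. Math. 744 (2018); arXiv:1307.5473.

\bibitem[AC]{AC} J. A. \'Alvarez L\'opez and M. Calaza, \emph{Witten's perturbation on strata}, Asian J. Math. 21 (2017); arXiv:1205.0348.

\bibitem[BV]{BV} A. O. Barvinsky and G. A. Vilkovisky, \emph{Covariant perturbation theory (II)}, Nuclear Phys. B 333 (1990).

\bibitem[BL]{BL} J. Br\"uning and M. Lesch, \emph{Hilbert complexes}, J. Funct. Anal. 108 (1992).

\bibitem[BS1]{BS1} J. Br\"uning and R. Seeley, \emph{Regular singular asymptotics}, Adv. Math. 58 (1985).

\bibitem[BS2]{BS2} J. Br\"uning and R. Seeley, \emph{The resolvent expansion for second order regular singular operators}, J. Funct. Anal. 73 (1987).

\bibitem[BS3]{BS3} J. Br\"uning and R. Seeley, \emph{The expansion of the resolvent near a singular stratum of conical type}, J. Funct. Anal. 95 (1991).

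\bibitem[Ch1]{Ch1} J. Cheeger, \emph{On the spectral geometry of spaces with cone-like singularities}, Proc. Nat. Acad. Sci. USA 76 (1979).

\bibitem[Ch2]{Ch2} J. Cheeger, \emph{Spectral geometry of singular Riemannian spaces}, J. Differential Geom. 18 (1983).

\bibitem[CGT]{CGT} J. Cheeger, M. Gromov and M. Taylor, \emph{Finite propagation speed, kernel estimates for functions of the Laplace operator, and the geometry of complete Riemannian manifolds}, J. Differential Geom. 17 (1982).

\bibitem[HLV]{HLV} L. Hartmann, M. Lesch and B. Vertman, \emph{Resolvent trace asymptotics on stratified spaces}, Pure Appl. Anal. 3 (2021); arXiv:1810.04204.

\bibitem[Hi]{Hi} M. Hilsum, \emph{Signature operator on Lipschitz manifolds and unbounded Kasparov bimodules}, Lecture Notes in Math. 1132, Springer, 1985.

\bibitem[KM]{KM} A. Kriegl and P. Michor, \emph{The convenient setting of global analysis}, Amer. Math. Soc., 1997.

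\bibitem[MV]{MV} R. Mazzeo and B. Vertman, \emph{Analytic torsion on manifolds with edges}, Adv. Math. 231 (2012); arXiv:1103.0448.

\bibitem[OPS]{OPS} B. Osgood, R. Phillips and P. Sarnak, \emph{Compact isospectral sets of surfaces}, J. Funct. Anal. 80 (1988).

\bibitem[Sc]{Sc} D. Schueth, \emph{Heat coefficients of surfaces with curved conic singularities}, arXiv:2511.22255.

\bibitem[Su]{Su} A. Suleymanova, \emph{On the spectral geometry of manifolds with conic singularities}, arXiv:1710.05355.

\bibitem[Wi]{Wi} K.-O. Widman, \emph{H\"older continuity of solutions of elliptic systems}, Manuscripta Math. 5 (1971).

\end{thebibliography}

\end{document}
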